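\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Int}{int}
\def\ep{\epsilon}

\begin{document}
\title[Optimal bounds for the boundary depth]{Optimal displacement bounds for the boundary depth, and periodic points on all closed symplectic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the best constant in Usher's bound for the boundary depth of a Hamiltonian by the displacement energy of its support. It is $1$ on every closed surface, greater than $1$ on every closed symplectic four-manifold, and exactly $2$ on every closed symplectic manifold of dimension at least six. It is also $1$ for convex supports in aspherical manifolds. We then bound the boundary depth from below for two disjoint copies of a Hamiltonian. As an application, on any closed symplectic manifold, a nontrivial diffeomorphism generated by a Hamiltonian with displaceable support has infinitely many periodic points inside that support.
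\end{abstract}
\maketitle

\section{Introduction}

Let $(M,\omega)$ be a closed connected symplectic manifold of dimension $2n$. The \emph{boundary depth} $\beta(K)$ of a Hamiltonian $K\colon(\mathbb R/\mathbb Z)\times M\to\mathbb R$ was introduced by Usher \cite{U1}. It is the length of the longest finite bar in the filtered Floer homology of $K$, and it extends by continuity to degenerate $K$. Write $\supp K$ for the closure of $\bigcup_t\{K(t,\cdot)\neq0\}$, and for compact $S\subset M$ put
\[
e(S)=\inf\{\|H\|:\phi_H^1(S)\cap S=\varnothing\},\qquad \|H\|=\int_0^1(\max H_t-\min H_t)\,dt .
\]
The applications in \cite{U1} rest on part (iv) of its main theorem: if $K$ does not change sign and $|K|\le\ep$ outside $S$, then $\beta(K)\le 2e(S)+2\ep$.

Usher later treated Hamiltonians of arbitrary sign \cite[Corollary 5.12]{U2}. The best general estimate known to us comes from Kislev and Shelukhin \cite{KS}, who bound $\beta$ by the spectral norm $\gamma$. This gives $\beta(K)\le2e(\supp K)$, and the factor $2$ can be dropped when $K$ has a sign. See \cite{GT}, \cite{CZ} for related work on disjoint supports and on the associated capacity. By analogy with the sharp energy-capacity inequality \cite{U0}, one would like to know whether $\beta(K)\le e(\supp K)$ always holds and, if not, what the best constant is.

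Our main theorem answers this and adds an estimate in the opposite direction. Coefficients are in any field, and $\bar K(t,x)=-K(-t,x)$ generates the inverse of $\phi_K^1$.

\begin{theorem}\label{main}
Let $S\subset M$ be compact and displaceable.
\begin{itemize}
\item[(i)] If $|K|\le\ep$ outside $S$, then $\beta(K)\le 2e(S)+2\ep$. If in addition $K$ does not change sign, then $\beta(K)\le e(S)+\ep$.
\item[(ii)] Suppose that $M$ is a surface, or that $\omega$ and $c_1$ vanish on $\pi_2(M)$ and $S$ is a finite disjoint union of symplectically embedded convex bodies. Then every $K$ supported in $S$, of any sign, satisfies $\beta(K)\le e(S)$.
\item[(iii)] The supremum of $\beta(K)/e(\supp K)$ over nonzero $K$ with displaceable support is greater than $1$ whenever $\dim M\ge4$. It equals $2$ if $\dim M\geq6$, or if $\dim M=4$ and $M$ contains a closed connected symplectic surface of self-intersection zero. For every $M$, the supremum over $K\le0$ equals $1$.
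\item[(iv)] Let $S$ be connected and displaced by the Hamiltonian diffeomorphism $g$, and let $K$ be supported in $S$ with $\phi_K^1\neq\mathrm{id}$. There is $\eta>0$, independent of the field, such that
\[
\max\{\beta(K+K\circ g^{-1}),\ \beta(K+\bar K\circ g^{-1})\}\ge\eta .
\]
\end{itemize}
\end{theorem}

\begin{proof}
Part (i) is a direct consequence of \cite{KS} and \cite{U0}; we record the deduction as Proposition \ref{upper}. Part (ii) is Corollary \ref{surfaces}, part (iii) is Proposition \ref{sharp}, and part (iv) is Proposition \ref{lower}.
\end{proof}

Thus $\beta(K)\le e(\supp K)$ holds for all $K$ exactly when $M$ is a surface. Part (ii) cannot be deduced from $\beta\le\gamma$. Indeed $\gamma$ comes arbitrarily close to $2e$ for bumps of opposite signs in two small discs in a torus, and also on long ellipsoids \cite{AAC}. We do not determine the best constant on four-manifolds, such as $\mathbb CP^2$, that have no symplectic surface of square zero; there it lies in $(1,2]$.

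\subsection{Periodic points of Hamiltonians with displaceable support}

Viterbo \cite{Vi} showed that a nontrivial compactly supported Hamiltonian diffeomorphism of $\mathbb R^{2n}$ has infinitely many periodic points inside its support. This was extended to displaceable supports, under asphericity assumptions, in \cite{Sc}, \cite{FS}, \cite{Gu}. Theorem 1.4 of \cite{U1} allows any closed $M$. It requires that $\omega$ be aspherical near the support, that the displacement energy be small, and that $K$ be nonpositive with a flat autonomous minimum. The following result has none of these hypotheses.

\begin{theorem}\label{inf}
Let $K$ be a Hamiltonian with displaceable support on any closed symplectic manifold, and suppose that $\phi=\phi_K^1\ne\mathrm{id}$. Then $\phi$ has infinitely many periodic points in the interior of $\supp K$. More precisely, at least one of the following holds.
\begin{itemize}
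\item[(a)] There is a convergent sequence of capped $1$-periodic orbits with pairwise distinct actions.
\item[(b)] For every sufficiently large prime $p$, either $\phi$ has a point of minimal period $p$, or it has a fixed point at which $d\phi$ has a primitive $p$th root of unity as an eigenvalue.
\end{itemize}
\end{theorem}

\begin{proof} See Section \ref{infsect}. \end{proof}

In particular, if the interior of $\supp K$ contains only finitely many fixed points, then every large prime is a minimal period. A plateau of $K$, or a single closed trajectory of an autonomous flow, cannot account for (a) or (b). However, we do count rest points of the flow inside the support, which \cite{U1} does not. So Theorem \ref{inf} produces infinitely many nonconstant orbits when there are finitely many such rest points, but it does not formally contain Theorem 1.4 of \cite{U1}. We do not know whether all large primes must occur as minimal periods in general.

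The proof follows Shelukhin's approach to the Hofer--Zehnder conjecture \cite{Sh}, in which a Smith inequality is set against a uniform bound on $\beta$; see also \cite{AL}, \cite{ACPS}. That approach needs a finite bar to start from, and $K$ may have none. Theorem \ref{main}(iv) supplies one by doubling $K$, which only duplicates its dynamics.

Section \ref{bkgd} collects the Floer theory that we use. Sections \ref{uppersect}, \ref{linksect} and \ref{lowersect} prove the upper bounds, their optimality and the lower bound. Section \ref{degsect} controls short bars near a degenerate Hamiltonian, and Section \ref{infsect} proves Theorem \ref{inf}.

\section{Background from Floer theory}\label{bkgd}

We use $\iota_{X_H}\omega=-dH$ and $\mathcal A_H(x,w)=\int H(t,x(t))\,dt-\int w^*\omega$. These conventions differ from those of \cite{U1} by $H\mapsto-H$. An \emph{orbit} is a contractible $1$-periodic orbit unless we say otherwise, and a \emph{domain} is a compact codimension-zero submanifold with boundary. The Hamiltonian $H\#K$ generates $\phi_H^t\phi_K^t$, with time reparametrized if needed, and $H^{\#p}(t,x)=pH(pt,x)$.

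For semipositive $M$ the constructions below are classical \cite{HS}. For general $M$ and a general field we use the integral Floer theory of Bai and Xu \cite{BX}. Besides the formal properties listed here, we use two standard features of the counts. A nonzero count forces the existence of a possibly broken or nodal solution. Where there is no bubbling and all solutions are regular, the counts are the classical ones.

Fix a field $\mathbb F$. Let $\Lambda$ be the field of series $\sum a_jT^{\lambda_j}$ with $a_j\in\mathbb F$ and $\lambda_j\to\infty$. Let $\nu$ be its valuation and $\Lambda_0=\{\nu\ge0\}$. For nondegenerate $H$, let $C(H)$ be the free $\Lambda_0$-module on the orbits, with the differential $\partial$ that weights a Floer cylinder $u$ by $T^{E(u)}$. Its homology is
\[
V(H)\cong\Lambda_0^{\,b}\oplus\bigoplus_j\Lambda_0/T^{\beta_j},\qquad b=\dim H_*(M;\mathbb F).
\]
The \emph{bar lengths} $\beta_1\ge\beta_2\ge\cdots>0$ are the valuations of the nonzero entries in the Smith normal form of $\partial$. If there are $N$ orbits, there are $(N-b)/2$ bar lengths. Padded with zeros, each $\beta_j$ is $1$-Lipschitz for $\|\cdot\|$, and $\beta(H)=\beta_1\le\|H\|$ \cite{U1}, \cite{UZ}. The complex of $\bar H$ is dual to that of $H$, so $\beta(\bar H)=\beta(H)$. The bar lengths below $\ep$ depend only on $\partial$ modulo $T^\ep$.

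\begin{lemma}\label{potential}
Let $\ep$ be below the energy needed for bubbling. Suppose that $a$ is a real function on the orbits such that each Floer cylinder from $x$ to $y$ of energy less than $\ep$ has energy $a(x)-a(y)$. Then each bar length below $\ep$ is a difference of two values of $a$.
\end{lemma}

\begin{proof}
Modulo $T^\ep$ the entries of $\partial$ have the form $n_{xy}T^{a(x)-a(y)}$ with $n_{xy}\in\mathbb F$. Gaussian elimination with pivots of least valuation preserves this form.
\end{proof}

For $H\ge H'$, monotone continuation, weighted by the drop in action, gives a map $C(H)\to C(H')$. These maps identify all the spaces $V(H)\otimes\Lambda$ with one finite-dimensional, unital, graded-commutative algebra $HF$. Let $L(H)\subset HF$ be the image of $V(H)$. The spectral numbers $\rho(H;a)=\inf\{t:T^ta\in L(H)\}$, for $a\neq0$, extend continuously to all $H$. They have the following standard properties \cite{Sc}, \cite{Oh}, \cite{Os}, \cite{U0}.
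\begin{itemize}
\item[(S1)] $\rho$ is nondecreasing in $H$, $\rho(H+c;a)=\rho(H;a)+c$ for $c\in\mathbb R$, and $\rho(0;1)=0$.
\item[(S2)] $\rho(H\#K;ab)\le\rho(H;a)+\rho(K;b)$.
\item[(S3)] $\rho(H;a)$ depends only on the mean value of $H$ and the conjugacy class of its flow in the universal cover of the Hamiltonian group.
\item[(S4)] If $\phi_H^1$ displaces $\supp f$, then $\rho(H\#f;a)=\rho(H;a)$.
\item[(S5)] $\rho(K;1)\le e(\supp K)$.
\end{itemize}
The inequality of Kislev and Shelukhin \cite{KS} is
\begin{equation}\label{ks}
\beta(K)\le\gamma(K):=\rho(K;1)+\rho(\bar K;1).
\end{equation}
Its proof is formal. For $t>\gamma(K)$, the products with representatives of the unit for $\bar K$ and $K$ factor multiplication by $T^t$ on $V(K)$ through the homology of an arbitrarily small Hamiltonian, whose bars are arbitrarily short.

Next we recall the Mayer--Vietoris square of Varolgunes \cite{Va}, with its proof.

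\begin{prop}\label{mv}
Let $H_{ij}=H_{00}+iP+jQ$, for $i,j\in\{0,1\}$, be nondegenerate, with $P,Q\ge0$. Suppose that none of their orbits meets both $\supp P$ and $\supp Q$. Then the cones of $C(H_{11})\to C(H_{10})$ and $C(H_{01})\to C(H_{00})$ are quasi-isomorphic, and there is an exact triangle
\[
V(H_{11})\to V(H_{10})\oplus V(H_{01})\to V(H_{00})\to V(H_{11}).
\]
\end{prop}

\begin{proof}
The square of continuation maps commutes up to a chain homotopy. This homotopy is defined over $\Lambda_0$, since monotone homotopies form a convex set. We must show that the total complex is acyclic. It is finite and free, so we may reduce modulo the maximal ideal of $\Lambda_0$. Only $s$-independent solutions then contribute, so the complex splits as a sum over loops $x$. If $x$ misses $\supp P$, it is an orbit of $H_{1j}$ exactly when it is an orbit of $H_{0j}$, and the constant cylinder between them is regular. Hence both maps in the $P$ direction are isomorphisms on the summand of $x$, which is therefore acyclic. The same applies if $x$ misses $\supp Q$.
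\end{proof}

Let $U$ be a domain, let $A\ge A'$ be supported in $\Int U$, and let $B\ge B'$ be supported in $M\setminus U$. The proposition applies to arbitrarily small perturbations of $A+B$, $A+B'$, $A'+B$, $A'+B'$. To obtain them, add a small Morse function that is regular and locally constant along $\partial U$. Then perturb $A,A'$ within $\Int U$ and $B,B'$ within $M\setminus U$, keeping the inequalities. All four flows preserve $\partial U$.

For example, take $A'=B'=0$. If $T^t\in L(H_{10})\cap L(H_{01})$, its two preimages differ in $V(H_{00})$ by a torsion element, and $\beta(H_{00})$ is arbitrarily small. Exactness gives (compare \cite{HLS})
\begin{equation}\label{max}
\rho(A+B;1)\le\max\{\rho(A;1),\rho(B;1)\}\qquad(A,B\ge0).
\end{equation}

The last ingredient is used only in Section \ref{infsect}. It is due to Shelukhin \cite{Sh} for monotone $M$; see \cite{AL} for semipositive $M$ and \cite[Theorem 2.20]{BSWX} in general.

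\begin{theorem}[Smith inequality]\label{smith}
If $p$ is prime, $\mathbb F=\mathbb F_p$, and $H$ and $H^{\#p}$ are nondegenerate, then $p\sum_j\beta_j(H)\le\sum_j\beta_j(H^{\#p})$.
\end{theorem}

\section{Upper bounds for the boundary depth}\label{uppersect}

\begin{prop}\label{upper}
Theorem \ref{main}(i) holds.
\end{prop}

\begin{proof}
We have $K,\bar K\le\ep+F$ for some $F\ge0$ supported in an arbitrarily small neighborhood of $S$. By (S1) and (S5), both terms in \eqref{ks} are at most $\ep+e(S)$. If $K$ has a sign, one of them is at most $0$.
\end{proof}

To remove the sign condition, we raise $K$ outside its support until, up to a constant, it has a sign. In suitable degrees this cannot shorten the longest bar.

\begin{prop}\label{convex}
Let $U$ be a finite disjoint union of displaceable domains $U_i$. Suppose that $\omega$ and $c_1$ vanish on $\pi_2(M)$ and the $U_i$ are symplectically embedded smooth convex bodies of positive curvature, or that $M=S^2$ and the $U_i$ are discs. If $\supp K\subset\Int U$, then $\beta(K)\le\max_ie(U_i)$.
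\end{prop}

\begin{proof}
Fix $a>\max e(U_i)$, and enlarge the $U_i$ radially to disjoint domains $U_i^+$ with $e(U_i^+)<a$. Let $r$ be the function, homogeneous of degree two, that has $\partial U_i$ as a level set; on a disc take $r=\pi|z|^2$. Let $h$ be a $C^2$-small Morse function on $M$ whose only critical point in $U_i^+$ is a minimum, and which is an increasing affine function of $r$ on the collar $U_i^+\setminus\Int U_i$. Replace $K$ by a nondegenerate perturbation of $K+h$ that agrees with $h$ outside a compact subset of $\Int U$. It suffices to show that $\beta(K)\le a$ up to an error that tends to zero with the perturbation.

In both cases there are finitely many capped orbits in each degree. Let $HF^t_k$ be the homology in degree $k$ of the subcomplex of action less than $t$, graded so that critical points of $h$ have their Morse indices. The proof of Proposition \ref{mv} applies at each level $t$. Duality matches the finite bars of $K$ in degree $k$ with those of $\bar K$ in degree $2n-1-k$, and the hypotheses are symmetric in $K$ and $\bar K$. So we may assume that $k\ge1$ in the aspherical case, and that $k$ is odd on $S^2$.

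Suppose that $x\in HF_k^t(K)$ dies at a level $t'$. After increasing $t$ by at most $2\|h\|$, we may assume that $HF_k^t(h)$ injects into total Floer homology. We show that $x$ dies by level $t+a$.

For large $R$, let $B$ vanish near $U$, increase with $r$ on the collars, and equal $R$ outside $\bigcup U_i^+$. Perturb it near the nonconstant orbits so that $G=h+B$ is nondegenerate. Let $\mathcal C$ be the cone of $C(K+B)\to C(K)$. Choose a nondegenerate $K^+\ge\max(K,h)$ with $K^+-h$ supported in $\Int U$. Two applications of Proposition \ref{mv}, through the cone of $C(K^++B)\to C(K^+)$, identify $\mathcal C$ with the cone of $C(G)\to C(h)$. So we have exact sequences
\begin{equation}\label{les}
HF_k^\tau(G)\to HF_k^\tau(h)\to H_k^\tau(\mathcal C)\to HF_{k-1}^\tau(G),
\end{equation}
natural in $\tau$. We claim that $H_k^t(\mathcal C)\to H_k^{t'}(\mathcal C)$ is injective for large $R$.

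Granting the claim, $x$ maps to zero in $H_k^t(\mathcal C)$, so it lifts to $\tilde x\in HF_k^t(K+B)$. Up to a small error, $R-(K+B)$ is a sum of nonnegative Hamiltonians supported in the $U_i^+$. By \eqref{max}, (S1), (S5) and \eqref{ks},
\[
\rho(\overline{K+B};1)<a-R\qquad\text{and}\qquad\beta(K+B)<a .
\]
By (S2), the first inequality gives $\rho(K+B;y)>\rho(0;y)+R-a$ for every nonzero class $y$. For large $R$ this exceeds $t$ for all $y$ of degree $k$, so $\tilde x$ vanishes in total homology. By the second inequality $\tilde x$, and hence $x$, dies by level $t+a$.

\emph{The claim in the aspherical case.} Closed characteristics on a convex hypersurface have lower Conley--Zehnder index at least $n+1$ \cite{HWZ}. The nonconstant orbits of $G$ therefore have index $\mu\ge n$, that is, degree $n-\mu\le0$. The other orbits are minima, or have action close to $R$. So for large $R$ no generator of degree $k$ has action below $t'$. Hence $HF_k^{t'}(G)=0$, and $HF_{k-1}^t(G)\to HF_{k-1}^{t'}(G)$ is injective. Since $HF_k^t(h)\to HF_k^{t'}(h)$ is also injective, the claim follows from \eqref{les}.

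\emph{The claim on $S^2$.} Here $HF_k^t(h)=0$, so it suffices to show that $HF_{k-1}^t(G)=0$. Normalize the area to be $1$; then $r<1/2$ on each $U_i^+$. On each collar, let the slope of $G$ rise to a noninteger value while $G\le1$, stay constant, and fall only where $G\geq R-1$. The integer part $N$ of the largest slope tends to infinity with $R$.

The circle of slope $j$ in the convex part gives generators $x_j,y_j$ of degrees $-2j$ and $1-2j$ when capped in the disc. Let $x_0$ be the minimum. The circle of slope $j$ in the concave part gives degrees $1-2j$ and $2-2j$. The actions are close to $G-jr$, and recapping adds $(4m,m)$ to degree and action, with $m\in\mathbb Z$. Thus a generator of degree $k-1$ has action at least $G+j(\frac12-r)-C$, where $C$ depends only on $k$ and $j=0$ for constant orbits. For large $R$, a chain of even degree $k-1$ and action below $t$ is therefore a combination of recappings of the $x_j$ with $j<N$.

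Let $D=\{G\le R/2\}$, a union of discs. Suppose that a Floer cylinder $u$ has both ends in $D$ and has degree $d$ over $M\setminus D$. Its energy density is $u^*\omega-\partial_s(G\circ u)\,ds\,dt$, and $G$ is constant on $\partial D$. So the part of $u$ outside $D$ has energy $d\cdot\operatorname{area}(M\setminus D)$. Hence $d\ge0$, and if $d=0$ then $u$ stays in one disc.

The cylinders with $d=0$ thus give, on each disc, the Floer differential $\partial_0$ of a convex radial Hamiltonian on $\mathbb C$. That complex has one generator in each degree $0,\dots,-2N$, and its homology is concentrated in degree $-2N$. So $\partial_0x_j$ is a nonzero multiple of $y_{j+1}$ for $j<N$. Cylinders with $d>0$ lower $m$. Looking at the terms with the largest $m$, we see that no nonzero chain as above is a cycle.
\end{proof}

\begin{lemma}\label{fill}
A connected domain $U$ displaced by a Hamiltonian diffeomorphism $g$ lies in a connected domain $\hat U$, also displaced by $g$, such that $\partial\hat U\subset\partial U$ and $M\setminus\hat U$ is connected.
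\end{lemma}

\begin{proof}
Let $W$ be the component of $M\setminus U$ containing $gU$, and put $\hat U=M\setminus W$. This set is connected and misses $gU$, so it lies in one component $W'$ of $M\setminus gU$. If $gW\ne W'$, then $gW\subset W\setminus gU$, which is impossible because $g$ preserves volume. So $\hat U\subset gW=M\setminus g\hat U$.
\end{proof}

\begin{cor}\label{surfaces}
Theorem \ref{main}(ii) holds.
\end{cor}

\begin{proof}
For convex bodies, apply Proposition \ref{convex} to slightly larger smooth ones of positive curvature.

Let $M$ be a surface and let $g=\phi_H^1$ displace $S$. Choose a domain displaced by $g$ with $S$ in its interior, and apply Lemma \ref{fill} to each component. Essential simple closed curves are nondisplaceable, so each $\hat U$ is planar and its boundary circles separate $M$. As $\hat U$ and its complement are connected, there is only one such circle. So $\hat U$ is a disc, of less than half the total area. Two of these discs have disjoint boundaries and do not cover $M$, so they are nested or disjoint. Proposition \ref{convex}, applied to the maximal ones, gives $\beta(K)\le\|H\|$.
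\end{proof}

\section{Linked submanifolds and long bars}\label{linksect}

For a function $K$ on $M$, let $\beta_{\rm M}(K)$ be the supremum of $0$ and the numbers $t'-t$ such that some class in $H_*(\{K\le t\})$ vanishes in $H_*(M)$ but not in $H_*(\{K<t'\})$. This quantity is governed by linking \cite{U3}. We will place a maximum and a minimum along two linked submanifolds whose neighborhoods can be displaced simultaneously. Call $K$ \emph{slow} if its flow has no nonconstant closed trajectory of period at most $1$.

\begin{lemma}\label{slow}
There is $\ep_0>0$ such that $\beta(K)=\beta_{\rm M}(K)$ for every slow $K$ with $\|K\|_{C^1}<\ep_0$.
\end{lemma}

\begin{proof}
Take $3\ep_0$ below the bubbling threshold. Let $\lambda\in(0,1]$, and let $K'$ be nondegenerate and $C^\infty$-close to $\lambda K$. Its orbits $x$ are short loops near critical points of $K$. Let $a(x)$ be the action for the small capping.

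Let $u$ be a Floer cylinder from $x$ to $y$ with $E(u)<3\ep_0$. By the Floer equation, the integral of $|du|^2$ over any cylinder of length $2$ is at most $C\ep_0$, where $C$ denotes constants independent of $K$. So each interval $[j,j+1]$ contains an $s$ for which $u(s,\cdot)$ has length at most $C\sqrt{\ep_0}$. Filling these loops by small discs cuts the capped cylinder into spheres of area at most $C\ep_0$. For small $\ep_0$ these spheres vanish in real homology, because a fixed basis of integral closed $2$-forms has integrals of modulus less than $1$ on them. Hence $E(u)=a(x)-a(y)$.

Since $\beta(K')\le\|K'\|<3\ep_0$, Lemma \ref{potential} applies to the longest bar. In the limit, $\beta(\lambda K)/\lambda$ is a critical value of $K(x)-K(y)$ on $M\times M$. It is continuous in $\lambda$, so it is constant by Sard's theorem. For a Morse function $f$ and small $\lambda$, the low-energy Floer differential of $\lambda f$ is the Morse differential, so $\beta(\lambda f)=\lambda\beta_{\rm M}(f)$. Thus $|\beta(K)-\beta_{\rm M}(f)|\le\|K-f\|$. Now let $f\to K$.
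\end{proof}

Call a closed submanifold $N$ \emph{good} if it lies in the interior of a compact codimension-two symplectic submanifold $P$ with trivial symplectic normal bundle.

\begin{lemma}\label{bump}
Let $W$ be a neighborhood of a good $N$. There is $C$ such that for all small $a>0$ and all $\delta\in(0,1)$ there is a slow $K_N\ge0$, supported in $W$, with $K_N|_N=(1-\delta)a$ and $\|K_N\|_{C^1}\le C\sqrt a$. Its support is displaced by a Hamiltonian supported in $W$ with values in $[0,(1+\delta)a]$.
\end{lemma}

\begin{proof}
Shrink $P$ so that $P\subset W$. For small $a$, the product of $P$ with the disc $D$ of area $4a$ embeds symplectically in $W$. Let $\psi\colon P\to[0,1]$ be supported in the interior and equal to $1$ on $N$. Let $q\geq 0$ be supported in $[0,1)$, with $q(0)=1-\delta$ and $-1<q'\le0$. Put
\[
K_N(w,z)=a\,\psi(w)\,q(\pi|z|^2/a).
\]
The $C^1$ bound is immediate. The flow preserves $|z|$ and $\psi(w)$. It turns $z$ by less than a full turn in unit time, and moves $w$ by the flow of $c\psi$ for some $c\in[0,a]$. The latter is slow for small $a$ by Yorke's estimate \cite{Y}. So $K_N$ is slow.

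The disc of area $a$ is displaced by a function $F$ compactly supported in $D$ with values in $[0,(1+\delta)a]$: place it symplectically in a slightly larger rectangle, and cut off a linear function that translates the rectangle off itself. Then $\tilde\psi(w)F(z)$ displaces $\supp K_N$, where $\tilde\psi$ is a cutoff equal to $1$ near $\supp\psi$.
\end{proof}

\begin{prop}\label{sharp}
Theorem \ref{main}(iii) holds.
\end{prop}

\begin{proof}
The upper bounds are in Proposition \ref{upper}. Suppose that $N_+,N_-$ are disjoint and good, and that $[N_-]$ vanishes in $H_*(M)$ but not in $H_*(M\setminus N_+)$. Using disjoint neighborhoods, put $K=K_{N_+}-K_{N_-}$. Then
\[
N_-\subset\{K\le-(1-\delta)a\},\qquad \{K<(1-\delta)a\}\subset M\setminus N_+ .
\]
So $\beta(K)\ge2(1-\delta)a$ by Lemma \ref{slow}. The sum of the two displacing Hamiltonians still takes values in $[0,(1+\delta)a]$, so $e(\supp K)\le(1+\delta)a$. The ratio tends to $2$ as $\delta\to0$.

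For $n\ge3$, in a rescaled Darboux chart with coordinates $z_j=x_j+iy_j$, take
\[
N_+=\{|z|=1,\ z_n=0\},\qquad N_-=\{(x_1,0,\dots,0,z_n):(x_1-1)^2+|z_n|^2=\tfrac14\}.
\]
These spheres lie in $\{z_n=0\}$ and $\{z_2=0\}$, so they are good. The $3$-ball bounded by $N_-$ meets $N_+$ once, transversally, so their linking number is $\pm1$.

For $n=2$ and a symplectic surface $\Sigma$ of square zero, use a neighborhood $\Sigma\times D$. Take $N_+=\Sigma\times\{z',z''\}$, and let $N_-$ be a small circle around $z'$ in one fiber. Both are good. The circle bounds in $M$. It does not bound in $M\setminus N_+$, since it meets $\Sigma\times[z',z'']$ once.

In an arbitrary four-manifold, take the linked pair
\[
N_+=\{|z_1|^2+x_2^2=1,\ y_2=0\},\qquad N_-=\{z_1=0,\ |z_2-1|=\tfrac12\}
\]
in a chart. The circle $N_-$ is good. Fix a small $a$. A short translation in the $y_2$ direction displaces a neighborhood of $N_+$, and it is generated there by a function supported near $N_+$ with values in $[0,a]$. Let $K_+\ge0$ be $C^2$-small, supported in that neighborhood, and equal to some $b>0$ on $N_+$. Now choose $\delta<b/(2a)$. For $K=K_+-K_{N_-}$ we obtain
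\[
\beta(K)\ge b+(1-\delta)a>(1+\delta)a\ge e(\supp K).
\]

Finally, in any dimension let $N$ consist of two points and put $K=-K_N$. The points lie in different components of $\{K<0\}$. So $\beta(K)\ge(1-\delta)a$, while $e(\supp K)\le(1+\delta)a$.
\end{proof}

\section{Spectral invariants and a lower bound}\label{lowersect}

The quotient of $HF$ by a maximal ideal is a finite field extension of the complete field $\Lambda$, so $\nu$ extends to it. Let $\chi$ be the quotient map, and define
\[
\sigma(H)=\inf\{\rho(H;a)+\nu(\chi(a)):\chi(a)\ne0\}.
\]
This is a variant of the spectral number of a field summand used in \cite{EP}. For nondegenerate $H$ it is the least value of $\nu\circ\chi$ on the finitely generated module $L(H)$, so $\sigma$ is finite. It inherits monotonicity, the shift property, (S3) and (S4). It is subadditive under $\#$, and $\sigma(H)\le\rho(H;1)$. In particular $\sigma(0)=0$.

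If $F$ is autonomous with displaceable support, then for all $k\geq 1$
\[
k\sigma(F)\ge\sigma(kF)\ge-\sigma(-kF)\ge-e(\supp F),
\]
so $\sigma(F)\ge0$. By monotonicity,
\begin{equation}\label{heavy}
H\ge\kappa\text{ outside a compact displaceable set}\quad\Longrightarrow\quad\sigma(H)\ge\kappa .
\end{equation}

Let $U_1,U_2$ be disjoint displaceable domains, each with connected complement. In this section $A,A'$ are supported in $\Int U_1$, and $B,B'$ in $\Int U_2$. Put
\[
\sigma_1(A)=\inf_{B}\sigma(A+B),\qquad\sigma_2(B)=\inf_{A}\sigma(A+B).
\]

\begin{lemma}\label{min}
$\beta(A+B)\ge\min\{\sigma_1(A),\sigma_2(B)\}$.
\end{lemma}

\begin{proof}
Choose $A'\le\min(A,0)$ and $B'\le\min(B,0)$, and apply Proposition \ref{mv} to perturbations of the four sums. The map $V(H_{10})\oplus V(H_{01})\to V(H_{00})$ is onto after tensoring with $\Lambda$. So the connecting map takes values in the torsion of $V(H_{11})$, and exactness gives
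\[
T^{\beta(H_{11})}L(H_{00})\subset L(H_{10})+L(H_{01}).
\]
Apply $\nu\circ\chi$ and the ultrametric inequality, and let the perturbation tend to zero:
\[
\min\{\sigma(A+B'),\sigma(A'+B)\}\le\beta(A+B)+\sigma(A'+B')\le\beta(A+B).\qedhere
\]
\end{proof}

\begin{lemma}\label{positive}
If $\phi_A^1\ne\mathrm{id}$, then $\sigma_1(A)+\sigma_1(\bar A)$ has a positive lower bound independent of $\mathbb F$ and $\chi$.
\end{lemma}

\begin{proof}
Choose a nonzero function $f\ge0$ supported in a ball in $\Int U_1$ that $\phi_A^1$ displaces. For any $B,B'$, subadditivity, (S3) and (S4) give
\[
\sigma(f+B'\#B)\le\sigma(\bar A+B')+\sigma((A+B)\#f)=\sigma(\bar A+B')+\sigma(A+B).
\]
So it suffices to bound $\sigma_1(f)$ from below.

Let $U_2^+$ be a compact displaceable neighborhood of $U_2$. Since $M\setminus U_2$ is connected, there are Hamiltonian diffeomorphisms $\theta_1,\dots,\theta_m$ supported in it such that the sets where $f_j=f\circ\theta_j^{-1}$ is positive cover $M\setminus\Int U_2^+$. The zeros of $f_j$ are fixed by its flow, so $F=f_1\#\cdots\#f_m$ is positive wherever some $f_j$ is. Hence $F\ge\kappa>0$ outside $U_2^+$. For every $B$, (S3) and \eqref{heavy} give
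\[
m\,\sigma(f+B)=\sum_j\sigma(f_j+B)\ge\sigma(F+B\#\cdots\#B)\ge\kappa .
\]
Thus $\sigma_1(f)\ge\kappa/m$.
\end{proof}

\begin{prop}\label{lower}
Theorem \ref{main}(iv) holds.
\end{prop}

\begin{proof}
By Lemma \ref{fill}, $S$ lies in the interior of a domain $U_1$ that has connected complement and is disjoint from $U_2=gU_1$. Apply Lemma \ref{positive} on both sides. It gives $\eta>0$, independent of the field, such that $\sigma_1(A)\ge\eta$ for some $A\in\{K,\bar K\}$ and $\sigma_2(B)\ge\eta$ for some $B\in\{K\circ g^{-1},\bar K\circ g^{-1}\}$. By Lemma \ref{min} and duality, $\beta(A+B)=\beta(\bar A+\bar B)\ge\eta$. One of these two sums appears in the statement.
\end{proof}

\section{Short bars near degenerate Hamiltonians}\label{degsect}

\begin{definition}
A Hamiltonian has \emph{locally constant action} if any two sufficiently close orbits have the same action when their cappings differ by the short cylinder between them.
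\end{definition}

The space of orbits is compact, so this holds whenever alternative (a) of Theorem \ref{inf} fails.

Fix a compatible almost complex structure $J_0$. We use the following standard compactness fact. If $(H_i,J_i)\to(H,J_0)$ in $C^\infty$ and $u_i$ are Floer cylinders with $E(u_i)\to0$, then any sequence of translates of the $u_i$ subconverges in $C^\infty_{\rm loc}$ to a periodic orbit of $H$.

\begin{lemma}\label{finite}
If $H$ has locally constant action, there is an integer $m$, independent of the field, with the following property. For each $\ep>0$, every nondegenerate $H'$ sufficiently $C^\infty$-close to $H$ has at most $m$ bars of finite length at least $\ep$.
\end{lemma}

\begin{proof}
For a loop $\ell$ in a small $C^0$-neighborhood $\mathcal U$ of the set of orbits of $H$, put $a(\ell)=\mathcal A_{H'}(\ell)-\mathcal A_H(x)$. Here $x$ is any nearby orbit, and the cappings differ by the short cylinder. By hypothesis $a$ is well defined, and locally it differs from $\mathcal A_{H'}$ by a constant.

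By compactness there is $\ep_1>0$, below the bubbling threshold, such that for $(H',J)$ near $(H,J_0)$ all loops of a cylinder of energy less than $\ep_1$ lie in $\mathcal U$. The energy of such a cylinder is the difference of the values of $a$ at its ends. These values tend uniformly to $0$ as $H'\to H$. By Lemma \ref{potential}, $H'$ eventually has no bar length in $[\ep,\ep_1)$.

Fix one nondegenerate $H''$ with $\|H''-H\|<\ep_1/2$, and let $m$ be its number of orbits. Since bar lengths are Lipschitz, $H'$ has at most $m$ bar lengths that are at least $\ep_1$.
\end{proof}

The next lemma is a version, for arbitrary fixed sets, of the persistence theorem of Ginzburg and G\"urel \cite{GG} for isolated fixed points.

\begin{lemma}\label{iterate}
Let $p$ be an odd prime. Suppose that each contractible $p$-periodic orbit of $H$ is the iterate of a contractible $1$-periodic orbit at which $d\phi_H^1$ has no primitive $p$th root of unity as an eigenvalue. Then for all small $\ep>0$ and all nondegenerate $H'$ sufficiently $C^\infty$-close to $H$:
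\begin{itemize}
\item[(i)] the orbits of $H'^{\#p}$ are the iterates of those of $H'$, and are nondegenerate;
\item[(ii)] the bar lengths of $H'^{\#p}$ below $p\ep$ are, with multiplicity, $p$ times the bar lengths of $H'$ below $\ep$.
\end{itemize}
\end{lemma}

\begin{proof}
Regard the Floer equation of $H'^{\#p}$ as that of $H'$ on $\mathbb R\times(\mathbb R/p\mathbb Z)$, with $1$-periodic $J$. Let $\tau$ be the shift $t\mapsto t+1$, and call $\xi$ \emph{balanced} if $\sum_{j=0}^{p-1}\xi\circ\tau^j=0$.

Along a contractible $p$-periodic orbit of $H$, the linearized operator is $\partial_s+A$ with $A$ self-adjoint. A bounded solution of $(\pm\partial_s+A)\xi=0$ is independent of $s$ and lies in $\ker A$, as one sees by expanding in eigenfunctions. It corresponds to a fixed vector of $(d\phi_H^1)^p$, so by hypothesis it is $\tau$-invariant. Therefore
\begin{equation}\label{balanced}
\text{every bounded balanced solution of $(\pm\partial_s+A)\xi=0$ vanishes.}
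\end{equation}

We claim that, for small $\ep$ and $(H',J)$ near $(H,J_0)$, every solution $u$ in the contractible class with $E(u)<p\ep$ is $\tau$-invariant. Otherwise take counterexamples $u_i$ with $E(u_i)\to0$ and data tending to $(H,J_0)$. Embed $M$ in a Euclidean space and put $w_i=u_i\circ\tau-u_i$. This is balanced, and $\sup|w_i|\to0$ by compactness. Translate so that $|w_i|$ reaches half its supremum on $\{s=0\}$. Since $u_i$ and $u_i\circ\tau$ solve the same equation, elliptic estimates show that $w_i/\sup|w_i|$ subconverges to a solution of the linearized equation along an orbit of $H$. The limit is nonzero, bounded and balanced, contradicting \eqref{balanced}. The resulting $1$-periodic loops are contractible, being close to orbits of $H$.

The same normalization argument shows that neither the linearized operator $D_u$ nor its formal adjoint annihilates a nonzero bounded balanced section. For $s$-independent $u$, these facts prove (i). In general they show that $D_u$ is the direct sum of the period-one operator and an invertible operator on balanced sections. Choose $J$ so that the period-one cylinders of energy below $\ep$ are regular. Then the low-energy moduli spaces in the two periods coincide and are regular, and energies are multiplied by $p$.

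It remains to compare signs. The pullback of a Cauchy--Riemann operator on a cylinder, cap or sphere by the cyclic $p$-fold cover splits into isotypic parts. The invariant part has the kernel and cokernel of the original operator. Since $p$ is odd, the group action makes the other parts complex linear. So they are oriented, compatibly with homotopy and gluing. The signed counts therefore agree up to signs attached to the capped orbits. Recapping by a sphere $Z$ changes such a sign by $\varepsilon^{c_1(Z)}$, for a fixed $\varepsilon=\pm1$. If $x,y$ have degrees $d_x,d_y$ for reference cappings, an index-one cylinder from $x$ to $y$ involves a recapping with $c_1(Z)=\lceil d_y/2\rceil-\lfloor d_x/2\rfloor$. Thus, modulo $T^{p\ep}$, the matrix of $\partial$ for $H'^{\#p}$ is obtained from that for $H'$ by substituting $T^p$ for $T$ and changing the signs of rows and columns. This proves (ii).
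\end{proof}

\section{Existence of infinitely many periodic points}\label{infsect}

\begin{proof}[Proof of Theorem \ref{inf}]
At a point outside the interior of $\supp K$, each $K(t,\cdot)$ vanishes to infinite order. The point is therefore a constant orbit with action $0$ and $d\phi=I$. So in (a) all but finitely many of the orbits start in the interior. In (b) all of the points lie in the interior, and each serves for only finitely many primes. Hence it suffices to prove the alternative.

Choose a domain with $\supp K$ in its interior that is displaced by some $g$. Replace $K$ by its restriction to a component on which $\phi\ne\mathrm{id}$, extended by zero. By the previous paragraph, (a) or (b) for the new Hamiltonian implies the same for the old one. Put
\[
H_+=K+K\circ g^{-1},\qquad H_-=K+\bar K\circ g^{-1},\qquad e=e(\supp K).
\]
Each iterate of $H_\pm$, and its inverse, is a product of two Hamiltonians whose supports have displacement energy $e$. By \eqref{ks}, (S2) and (S5),
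\begin{equation}\label{uniform}
\beta(H_\pm^{\#p})\le4e\quad\text{for all $p$ and all fields.}
\end{equation}

Suppose that (a) fails. Then $K$ has locally constant action, and so do $H_\pm$, whose summands have disjoint invariant supports. Let $m$ be a constant from Lemma \ref{finite} that works for both, and let $\eta$ be given by Theorem \ref{main}(iv).

The $1$-periodic orbits of $K$, contractible or not, lie in finitely many free homotopy classes. So for all large primes $p$ the noncontractible ones have noncontractible $p$th iterates. Suppose that the conclusion of (b) fails for such an odd prime $p$. Then $H_+$ and $H_-$ satisfy the hypothesis of Lemma \ref{iterate}.

Work over $\mathbb F_p$, and choose $H\in\{H_+,H_-\}$ with $\beta(H)\ge\eta$. Take $\ep<\eta/2$ as in Lemma \ref{iterate}. Take a generic $H'$ so close to $H$ that Lemmas \ref{finite} and \ref{iterate} apply, that $\beta(H')\ge\eta/2$, and that $\beta(H'^{\#p})\le4e+1$, using \eqref{uniform}.

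Let $k$ be the number of bar lengths of $H'$ that are at least $\ep$, so $1\le k\le m$. By Lemma \ref{iterate}(i), $H'$ and $H'^{\#p}$ have equally many bar lengths. By Lemma \ref{iterate}(ii), the short ones contribute equally to the two sides of Theorem \ref{smith}, and exactly $k$ remain on each side. Cancelling the short ones gives
\[
p\,\eta/2\le p\sum_{j\le k}\beta_j(H')\le\sum_{j\le k}\beta_j(H'^{\#p})\le m(4e+1).
\]
Since $m$, $\eta$ and $e$ do not depend on $p$, this bounds $p$. So (b) holds.
\end{proof}

\end{document}
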